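\documentclass[11pt,reqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{\bf Classification of periodic waves in the fractional \\
Korteweg--de Vries equation with an arbitrary nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Periodic traveling waves with one crest and one trough per period are classified for the fractional Korteweg--de Vries equation of any order $\alpha\in(0,2)$ with any smooth nonlinearity. At a fixed speed, the heights of the crest and the trough determine the profile, the period, and the integration constant. A wave with prescribed heights exists unless it is obstructed by a pair of solitary waves or constant states, and it depends smoothly on the speed and the two heights. No convexity, growth, minimality, or Morse index assumption is made. For the fractional modified Korteweg--de Vries (mKdV) equation with $\alpha\in(\frac12,2)$, we determine the existence region and show that all $2\pi$-periodic single-lobe waves, with arbitrary integration constant, form one surface diffeomorphic to the plane. This solves a classification problem posed by Natali, Le, and Pelinovsky.
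\end{abstract}

\section{Introduction}

We classify the single-lobe periodic solutions of the stationary equation
\begin{equation}\label{stat}
D^{\alpha}\psi+c\psi+b=N(\psi),
\end{equation}
where $\psi:\R\to\R$ is bounded, $c$ and $b$ are real parameters, $N\in C^{\infty}(\R)$ is arbitrary, and $D^{\alpha}=(-\partial_x^2)^{\alpha/2}$ with $\alpha\in(0,2)$. The period is not prescribed. Throughout the paper we write
$$
f(u):=N(u)-cu .
$$

\begin{definition}\label{def-wave}
A periodic wave is a periodic solution of \eqref{stat} with a single-lobe profile: one period consists of an interval of strict decrease followed by an interval of strict increase. Its period is denoted by $2\ell$, its crest by $M:=\max\psi$, and its trough by $m:=\min\psi$. It is translated so that $\psi(0)=M$.
\end{definition}

Solutions of \eqref{stat} are the profiles of traveling waves $u=\psi(x-ct)$ of the generalized fractional KdV equation
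\begin{equation}\label{fkdv}
u_t+N(u)_x-(D^{\alpha}u)_x=0,
\end{equation}
and $N(u)=2u^3$ gives the fractional mKdV equation. The stability theory of a periodic wave is based on its mass, its momentum, and the linearized operator on $2\ell$-periodic functions,
\begin{equation}\label{operator}
\mathcal{M}:=\int_{-\ell}^{\ell}\psi\,dx,\qquad
\mathcal{F}:=\frac12\int_{-\ell}^{\ell}\psi^2dx,\qquad
\mathcal{L}:=D^{\alpha}-f'(\psi).
\end{equation}

For $\alpha=2$, periodic waves are classified in the phase plane. A wave with trough $m$ and crest $M$ exists exactly when the graph of a primitive of $f$ lies below its chord over $(m,M)$ and meets the chord transversally at both ends. The constant $b$ is the slope of the chord, and the profile is found by a quadrature. For $\alpha<2$ there is no initial-value problem to rely on. Complete classifications are known for two integrable equations with $\alpha=1$, the Benjamin--Ono equation \cite{AT} and the Peierls--Nabarro equation \cite{T}. The lack of such results for other nonlinearities is discussed in \cite{CCM}.

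Periodic waves of non-integrable fractional equations have mostly been studied at small amplitude \cite{J} or as constrained minimizers \cite{CCM,HS,HJ,NLP1}. The analysis of ${\rm Ker}(\mathcal{L})$ in \cite{HJ,NLP1} uses oscillation theory, and therefore needs the bound on the Morse index that minimality provides. For the fractional mKdV equation with $\alpha\in(\frac12,2]$, Natali, Le, and Pelinovsky \cite{NLP} constructed two families with $b=0$, as well as minimizers of a problem with two constraints. In \cite[Section 6]{NLP} they posed the problem of characterizing all single-lobe waves with arbitrary $b$. Minimization alone does not appear to suffice: already for $\alpha=2$, the computations in \cite{LP} show that the problem with two constraints has saddle points, which meet local minimizers at folds.

More is known about solitary waves. Ground states for power nonlinearities are unique \cite{FL,FLS}. Uniqueness among all positive solutions on the line was proved for the quadratic nonlinearity in \cite{FW}, and recently under monotonicity and concavity conditions on the nonlinearity in \cite{JZZ}. The closest substitute for an initial-value problem is the theorem in \cite{FLS} that a decaying radial solution of a linear equation with a radially nondecreasing potential is trivial if it vanishes at the origin. The potential $-f'(\psi)$ loses this monotonicity once $\psi$ crosses an inflection point of $N$, as every sign-changing mKdV wave does.

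We show that the phase-plane classification nevertheless has a counterpart for every $N$ and every $\alpha\in(0,2)$. The role of the separatrices is played by the following objects.

\begin{definition}\label{def-barrier}
Fix $c$. An elevation (depression) profile is a bounded even solution $\phi$ of \eqref{stat}, for some $b$, which is nonincreasing (nondecreasing) on $[0,\infty)$ and whose background $e:=\phi(\infty)$ satisfies $f'(e)\le0$. Constants are allowed, and necessarily $b=f(e)$. A barrier for $(m,M)$ consists of an elevation profile $\phi_+$ and a depression profile $\phi_-$, with backgrounds $e_+$ and $e_-$, such that
\begin{equation}\label{barrier}
\phi_+(0)=M,\qquad \phi_-(0)=m,\qquad e_-\le e_+,\qquad f(e_-)\ge f(e_+).
\end{equation}
\end{definition}

Our results are stated in three theorems. The first two hold for every nonlinearity.

\begin{theorem}[Existence and uniqueness]\label{main-1}
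Fix $\alpha\in(0,2)$, $N\in C^{\infty}(\R)$, $c\in\R$, and $m<M$. Exactly one of the following holds:
\begin{itemize}
\item[\rm(a)] there is a periodic wave with trough $m$ and crest $M$, for some $b$ and $\ell$;
\item[\rm(b)] there is a barrier for $(m,M)$.
\end{itemize}
In case {\rm(a)} the triple $(\psi,b,\ell)$ is unique, $\psi$ is even, and $\psi'<0$ on $(0,\ell)$.
\end{theorem}

\begin{remark}
If $c<\min_{[m,M]}N'$, then no barrier exists and {\rm(a)} holds. If $N$ is odd and $m=-M$, then uniqueness gives $b=0$ and $\psi(x+\ell)=-\psi(x)$.
\end{remark}

We denote by $z(\cdot)$ the dimension of the kernel, and by $\mathcal{L}|_{\{1,\psi\}^{\perp}}$ the compression of $\mathcal{L}$ to the orthogonal complement of $1$ and $\psi$. The Sobolev spaces $H^s_{\rm per}$ consist of $2\pi$-periodic functions.

\begin{theorem}[Smooth continuation]\label{main-2}
Fix $\alpha\in(0,2)$ and $N\in C^{\infty}(\R)$. The set $\mathcal{O}\subset\R^3$ of triples $(c,m,M)$ for which a periodic wave exists is open. The quantities $\ell$, $b$, and $\psi(\ell\,\cdot/\pi)\in H^s_{\rm per}$ are smooth functions on $\mathcal{O}$, for every $s$. At each point of $\mathcal{O}$,
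\begin{equation}\label{kernels}
z(\mathcal{L})=3-{\rm rank}\,\frac{\partial(\ell,b)}{\partial(m,M)},\qquad
z(\mathcal{L}|_{\{1,\psi\}^{\perp}})=4-{\rm rank}\,\frac{\partial(\ell,\mathcal{M},\mathcal{F})}{\partial(c,m,M)}.
\end{equation}
\end{theorem}

\begin{remark}
The set of periodic waves thus has no singular points. Folds and pitchforks of single-lobe waves, such as those found in \cite{NLP,LP}, are singularities of a projection of $\mathcal{O}$ onto other parameters. The Morse index of $\mathcal{L}|_{\{1,\psi\}^{\perp}}$, on which the stability criteria in \cite{NLP,LP} rest, can change only where the last Jacobian in \eqref{kernels} is singular.
\end{remark}

\begin{theorem}[Fractional mKdV equation]\label{main-3}
Fix $\alpha\in(\frac12,2)$ and $N(u)=2u^3$. There are numbers $1<M_0<M_*<\infty$ with the following properties.
\begin{itemize}
\item[\rm(i)] For $c=6$, an elevation profile with $\phi(0)=M$ exists if and only if $M\in[-1,M_*]$, and it is unique. Its background $E(M)$ is continuous in $M$. It equals $M$ on $[-1,1]$, is nonnegative on $[0,M_0]$, is negative and nonincreasing on $(M_0,M_*]$, and satisfies $E(M_*)=-1$.
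\item[\rm(ii)] Set $E:=-\infty$ outside $[-1,M_*]$. A periodic wave with speed $c$, trough $m$, and crest $M>m$ exists if and only if either $c\le0$, or $c>0$ and
\begin{equation}\label{criterion}
E\big(M\sqrt{6/c}\,\big)+E\big(-m\sqrt{6/c}\,\big)<0 .
\end{equation}
\item[\rm(iii)] The triples $(\psi,c,b)$ of all periodic waves of period $2\pi$ form a smooth surface in $H^{\alpha}_{\rm per}\times\R^2$ which is diffeomorphic to $\R^2$.
\end{itemize}
\end{theorem}

\begin{remark}
In particular, the odd waves, the even waves, and the single-lobe minimizers with two constraints of \cite{NLP} all belong to one connected family. This family contains every other single-lobe wave of the same period, whatever its Morse index.
\end{remark}

The proofs use nodal domains of the Caffarelli--Silvestre extension \cite{CS}, a tool applied to eigenfunctions in \cite{BK,FL,HJ}. Those works restrict the nodal domains by Courant's theorem. We restrict them by the sliding method \cite{BN}, which needs only monotonicity of the profiles. Its linear form is division by the horizontal derivative of the solution, a device also used for water waves; see, e.g., \cite{Stokes}. We absorb $b$ into a linearly growing term of the extension, so that the difference of two extensions vanishes together with its gradient at a common crest or trough. We then compare two waves twice, once aligned at their crests and once at their troughs.

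Uniqueness is proved in Section 2. Section 3 completes the proof of Theorem \ref{main-1} and proves Theorem \ref{main-2}. Section 4 treats the mKdV equation. Two explicit examples are given in Section 5, and the remaining questions are listed in Section 6. Appendix A shows that single-lobe profiles are even.

\section{Uniqueness of periodic waves}

This section proves the uniqueness statement of Theorem \ref{main-1} and shows that alternatives (a) and (b) exclude each other.

We begin with standard facts. By subordination, the kernel of $e^{-sD^{\alpha}}$ is a positive mixture of centered Gaussians. So is the kernel $G$ of $(D^{\alpha}+\Lambda)^{-1}$ for $\Lambda>0$, and $\int G\,dx=1/\Lambda$. The $2\ell$-periodization of a Gaussian has a negative derivative on $(0,\ell)$, by Jacobi's product formula. Hence convolution with any such mixture preserves the class of even $2\ell$-periodic functions that are nonincreasing on $[0,\ell]$. If $G_{\ell}$ is the periodization of $G$ and $G_{\infty}:=G$, then
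$$
k_{\ell}(x,x'):=G_{\ell}(x-x')-G_{\ell}(x+x')>0,\qquad x,x'\in(0,\ell),\quad \ell\in(0,\infty].
$$

When we consider solutions with values in a bounded interval, we fix $\Lambda$ such that $q:=f'+\Lambda>0$ on that interval. Equation \eqref{stat} is equivalent to
\begin{equation}\label{integral}
\psi=G*\big(f(\psi)+\Lambda\psi-b\big).
\end{equation}
Convolution with $G$ raises the H\"older exponent by any amount less than $\alpha$. Therefore bounded solutions are smooth, and each derivative is bounded in terms of bounds on $\psi$ and $b$.

\begin{lemma}\label{lem-monotone}
Every periodic wave is even. If a nonconstant solution $\psi$ is even, $2\ell$-periodic, and nonincreasing on $[0,\ell]$, then $\psi'<0$ on $(0,\ell)$ and $\psi''(0)<0<\psi''(\ell)$. The derivative of a nonconstant elevation or depression profile does not vanish on $(0,\infty)$.
\end{lemma}

\begin{proof}
Evenness is proved in Appendix A. By \eqref{integral}, the odd function $w:=-\psi'$ satisfies
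\begin{equation}\label{w-eq}
w(x)=\int_0^{\ell}k_{\ell}(x,x')\,q(\psi(x'))\,w(x')\,dx',
\end{equation}
so $w>0$ on $(0,\ell)$. The same argument applies with $\ell=\infty$. Since $\liminf_{x\to0^+}k_{\ell}(x,x')/x>0$, Fatou's lemma gives $w'(0)>0$. The point $x=\ell$ is treated in the same way.
\end{proof}

Let $v$ be smooth and bounded together with all its derivatives. Its \emph{extension} \cite{CS} is
$$
V(x,y):=C_1\int_{\R}(1+z^2)^{-\frac{1+\alpha}{2}}\,v(x-C_2y^{1/\alpha}z)\,dz,\qquad y\ge0 .
$$
For suitable positive constants $C_1,C_2,C_3$, we have $V(x,0)=v$, $-V_y(x,0)=D^{\alpha}v$, and
\begin{equation}\label{harmonic}
V_{yy}+a(y)V_{xx}=0\quad\text{for }y>0,\qquad a(y):=C_3\,y^{\frac{2}{\alpha}-2}.
\end{equation}
We call a function \emph{harmonic} if it belongs to $C^1(\R\times[0,\infty))$ and solves \eqref{harmonic}. Harmonic functions are real analytic for $y>0$. Since $a$ is integrable at $0$, the function $V$ and its $x$-derivatives are harmonic. Both $V$ and $yV_y$ are bounded. If $v(\pm\infty)=e$, then $V\to e$ as $|x|+y\to\infty$. The kernel of the extension is again a mixture of Gaussians, so $V_x(\cdot,y)$ inherits the strict sign of $v'$ given by Lemma \ref{lem-monotone}.

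If $\psi$ solves \eqref{stat} and $V$ is its extension, we call $U:=V-by$ the \emph{lift} of $\psi$. It is harmonic, and its boundary condition does not contain $b$:
\begin{equation}\label{robin}
-U_y=f(U)\quad\text{at }y=0 .
\end{equation}

We work in the half-strip $S:=[0,\ell]\times[0,\infty)$, which has a \emph{bottom} $y=0$, a \emph{left side} $x=0$, and a \emph{right side} $x=\ell$. For $\ell=\infty$ it is a quadrant with no right side. A \emph{nodal domain} of $K$ is a connected component of $S\cap\{K>0\}$ or of $S\cap\{K<0\}$. It is relatively open in $S$, and any two of its points are joined in it by a simple polygonal arc which lies in the interior of $S$ except for its endpoints.

Two forms of the maximum principle will be needed.

\begin{lemma}\label{lem-max}
Let $K$ be harmonic.
\begin{itemize}
\item[\rm(a)] Let $K\ge0$ near $p=(x_0,y_0)$ and $K(p)=0$. If $y_0>0$, or if $y_0=0$ and $K_y(p)\le0$, then $K\equiv0$.
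\item[\rm(b)] Let $\Omega$ be a positive nodal domain which misses the bottom. Assume that $K_x\ge0$ at the points of $\Omega$ on the left side and $K_x\le0$ at those on the right side. Then $K-\varepsilon y$ does not attain a positive maximum over $\overline{\Omega}$ for any $\varepsilon\ge0$. In particular, $\Omega$ is unbounded, and if $\ell<\infty$ and $K=\gamma y+O(1)$ on $S$, then $\gamma>0$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) For $y_0>0$ this follows from the strong maximum principle and analyticity. Let $y_0=0$ and $K\not\equiv0$, so that $K>0$ near $p$ when $y>0$. For a suitable $C$, the function
$$
\Theta=y\big(\delta^2-(x-x_0)^2\big)+Cy^{1+2/\alpha}
$$
is harmonic. Choose $\delta$, then $\eta$, then $\varepsilon$ small. Then $K\ge\varepsilon\Theta$ on the boundary of the rectangle $|x-x_0|\le2\delta$, $0\le y\le\eta$, and hence inside it. This gives $K_y(p)\ge\varepsilon\delta^2>0$.

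(b) A positive maximum would be attained at a point of $\Omega$, where $y>0$. By the strong maximum principle, Hopf's lemma on the sides, and analyticity, $K-\varepsilon y$ would be a positive constant. Then $\Omega=S$, which meets the bottom.
\end{proof}

The next lemma is the sliding argument. We allow two different nonlinearities for use in Section 4.

\begin{lemma}\label{lem-slide}
For $j=1,2$, let $U_j$ be harmonic, strictly decreasing in $x$ on $S$, and such that $-\partial_yU_j=f_j(U_j)$ at $y=0$. Let $\Omega$ be a bounded positive nodal domain of $U_1-U_2$ which misses the sides. Then $\Omega$ contains points $(x_1,0)$ and $(x_2,0)$ such that
$$
u:=U_1(x_1,0)=U_2(x_2,0)\qquad\text{and}\qquad f_1(u)>f_2(u).
$$
\end{lemma}

\begin{proof}
For $(x,y)\in\Omega$, let $(x_+,y)$ be the first point to its right at which $U_1=U_2$. Then
$$
U_1(x_+,y)=U_2(x_+,y)<U_2(x,y)<U_1(x,y).
$$
Hence there is a unique $\sigma=\sigma(x,y)\in(0,x_+-x)$ with $U_1(x+\sigma,y)=U_2(x,y)$, and $(x+\sigma,y)\in\Omega$. On $\overline{\Omega}\setminus\Omega$ the same relation holds with $\sigma=0$. By strict monotonicity, $\sigma$ is continuous on the compact set $\overline{\Omega}$. It therefore attains a maximum $\sigma_*>0$ at some $p=(x_2,y_2)\in\Omega$.

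The harmonic function $K(x,y):=U_2(x,y)-U_1(x+\sigma_*,y)$ is nonnegative near $p$ and vanishes at $p$. If $K\equiv0$, then $U_1>U_2$ on the vertical half-line through $p$, and $\Omega$ is unbounded. Thus Lemma \ref{lem-max}(a) gives $y_2=0$ and $0<K_y(p)=f_1(u)-f_2(u)$, where $x_1:=x_2+\sigma_*$.
\end{proof}

We call a harmonic function $K$ \emph{admissible} on $S$ if
\begin{itemize}
\item[(A1)] $|K_y|\le C|K|$ on the bottom, for some constant $C$;
\item[(A2)] every bounded nodal domain of $K$ meets a side.
\end{itemize}
Let $U_1,U_2$ be lifts of two solutions with the same $c$, each either strictly decreasing in $x$ on $S$ or independent of $x$. Then $U_1-U_2$ is admissible. Indeed, (A1) follows from \eqref{robin}. Property (A2) follows from Lemma \ref{lem-slide} if both lifts are strictly decreasing, and otherwise from the monotonicity of $U_1-U_2$ in $x$.

A zero of an admissible function at a corner of $S$ cannot be enclosed by a nodal domain.

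\begin{lemma}\label{lem-corner}
Let $K\not\equiv0$ be admissible and even in $x$, with $K(0,0)=0$. Then $K$ takes both signs in every neighborhood of $(0,0)$ in $S$, and no nodal domain meets both the left side and the bottom. Consequently, every bounded nodal domain meets the right side.
\end{lemma}

\begin{proof}
By (A1), $K_y(0,0)=0$, so the first claim follows from Lemma \ref{lem-max}(a). By (A2) and Lemma \ref{lem-max}(b), a bounded nodal domain which misses the right side meets both the left side and the bottom. Hence the third claim follows from the second.

Suppose that a nodal domain $\Omega_1$ meets the left side and the bottom. It contains an arc $\Gamma_1$ from the left side to a point $(x_1,0)$ with $0<x_1<\ell$. This arc cuts off a bounded neighborhood $R_1$ of $(0,0)$ in $S$ which misses the right side. By the first claim, $R_1$ meets a nodal domain $\Omega_2$ of the opposite sign. Since $\Omega_2$ cannot cross $\Gamma_1$, it lies in $R_1$. Therefore it too meets the left side and the bottom.

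Repeating this step gives nodal domains $\Omega_n$ of alternating signs, arcs $\Gamma_n\subset\Omega_n$ ending at $(x_n,0)$, and regions $R_n\supset\Omega_{n+1}$. The numbers $x_n$ decrease to some $x_{\infty}\ge0$. Since $\Omega_n$ crosses neither $\Gamma_{n-1}$ nor $\Gamma_{n+1}$, its points on the bottom lie in $(x_{n+1},x_{n-1})$.

Choose $k>0$ with $\cos kx_{\infty}=1$ and $k^{\alpha}>3C$, where $C$ is as in (A1). Let $\Theta\ge1$ be the extension of $2+\cos kx$. Then $\Theta_y+C\Theta<0$ on the bottom near $x_{\infty}$. Take $n$ so large that this holds at all bottom points of $\Omega_n$, and such that $K>0$ on $\Omega_n$. The quotient $K/\Theta$ attains its maximum $\lambda>0$ over $\overline{\Omega}_n$ at some $p\in\Omega_n$. The function $\lambda\Theta-K$ vanishes at $p$ and is nonnegative near $p$; here evenness is used if $p$ is on the left side. If $p$ is on the bottom, then
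$$
(\lambda\Theta-K)_y(p)\le\lambda(\Theta_y+C\Theta)(p)<0 .
$$
In all cases Lemma \ref{lem-max}(a) gives $K\equiv\lambda\Theta$, which contradicts $K(0,0)=0$.
\end{proof}

Applying this lemma at both corners gives the comparison principle on which Theorems \ref{main-1} and \ref{main-2} rest.

\begin{proposition}\label{prop-compare}
Let $\ell<\infty$, and let $K^0\le K^1$ be admissible functions on $S$ such that
\begin{itemize}
\item[\rm(i)] $K^0$ is even about $x=0$, $K^0(0,0)=0$, and $K^0_x\ge0$ on the right side;
\item[\rm(ii)] $K^1$ is even about $x=\ell$, $K^1(\ell,0)=0$, and $K^1_x\ge0$ on the left side;
\item[\rm(iii)] $K^j=\gamma_jy+O(1)$ on $S$, and either $\gamma_0=\gamma_1$ or $K^1(0,0)>0>K^0(\ell,0)$.
\end{itemize}
Then $K^0\equiv0$ or $K^1\equiv0$.
\end{proposition}

\begin{proof}
Suppose that neither function vanishes identically. Lemma \ref{lem-corner} applies to $K^0$, and it applies to $K^1$ with the two sides interchanged. Since $\gamma_0\le\gamma_1$, the following three cases are exhaustive.

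\emph{Case $\gamma_0<0$.} Let $\Omega^0$ be a positive nodal domain of $K^0$. It is bounded, so it meets the right side. It lies in a positive nodal domain $\Omega^1$ of $K^1$, which meets the right side and therefore misses the bottom. Lemma \ref{lem-max}(b) gives $\gamma_1>0$. Hence $K^1(0,0)>0$ by (iii). But $\Omega^0$ can be chosen to meet any given neighborhood of $(0,0)$, and for a small neighborhood we get $(0,0)\in\Omega^1$. This is a contradiction.

\emph{Case $\gamma_1>0$.} The pair $-K^1(\ell-x,y)\le-K^0(\ell-x,y)$ satisfies the same hypotheses and falls under the previous case.

\emph{Case $\gamma_0=\gamma_1=0$.} A negative nodal domain of $K^0$ which meets the left side would miss the bottom, contrary to Lemma \ref{lem-max}(b) for $-K^0$. Thus $K^1\ge K^0\ge0$ on the left side. Now let a nodal domain of $K^1$ meet the right side. It misses the bottom, and if it is negative it also misses the left side. For either sign this contradicts Lemma \ref{lem-max}(b). Hence $K^1=K^1_x=0$ on the right side, and $K^1\equiv0$ by uniqueness for the analytic Cauchy problem.
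\end{proof}

\begin{corollary}\label{cor-unique}
For given $(c,m,M)$ there is at most one periodic wave, and there is none if a barrier for $(m,M)$ exists.
\end{corollary}

\begin{proof}
Let $U_1,U_2$ be the lifts of two waves with constants $b_1,b_2$ and half-periods $\ell$ and $\ell+d$, where $d\ge0$. Set
$$
K^0(x,y):=U_1(x,y)-U_2(x,y),\qquad K^1(x,y):=U_1(x,y)-U_2(x+d,y).
$$
Since $U_2$ decreases in $x$ on $[0,\ell+d]$, Proposition \ref{prop-compare} applies with $\gamma_0=\gamma_1=b_2-b_1$. Hence the two waves are translates of each other. It follows that $d=0$, $b_1=b_2$, and the waves coincide.

Next, let $U$ be the lift of a wave, and let $U_{\pm}$ be the lifts of the profiles of a barrier. Set
$$
K^0(x,y):=U(x,y)-U_+(x,y),\qquad K^1(x,y):=U(x,y)-U_-(x-\ell,y).
$$
By \eqref{barrier},
$$
U_+\ge e_+-f(e_+)y\ge e_--f(e_-)y\ge U_-,
$$
so $K^0\le K^1$. Conditions (i) and (ii) hold by monotonicity. We have $\gamma_0=f(e_+)-b$ and $\gamma_1=f(e_-)-b$. If these differ, then $e_-<e_+$, so that $K^1(0,0)\ge e_+-e_->0$ and $K^0(\ell,0)\le e_--e_+<0$. By Proposition \ref{prop-compare}, the periodic wave is a translate of $\phi_+$ or $\phi_-$, which is impossible.
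\end{proof}

The same tools give a uniqueness statement for elevation profiles, which is used in Section 4.

\begin{lemma}\label{lem-solitary}
Two elevation profiles with the same value at $x=0$ coincide if their backgrounds satisfy $e_1\ge e_2$ and $f(e_1)\le f(e_2)$.
\end{lemma}

\begin{proof}
The difference of the lifts, $K=V_1-V_2+(f(e_2)-f(e_1))y$, is admissible on the quadrant. Suppose $K\not\equiv0$. By Lemma \ref{lem-corner}, $K$ has a negative nodal domain and no bounded nodal domain. If $e_1>e_2$, this is impossible because $K>0$ near infinity. If $e_1=e_2$, then $K\to0$ at infinity, and by Lemma \ref{lem-max}(b) every nodal domain meets the bottom. Hence none meets the left side. Thus $K=K_x=0$ there, and $K\equiv0$.
\end{proof}

\section{Existence and continuation of periodic waves}

This section shows that one of the alternatives of Theorem \ref{main-1} always holds, and then proves Theorem \ref{main-2}. Barriers will be obtained from long solutions of the forced equation
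\begin{equation}\label{forced}
D^{\alpha}\psi+b=f(\psi)+\delta\cos(\pi x/\ell),\qquad\delta\ge0 .
\end{equation}

\begin{lemma}\label{lem-limit}
Let $(\psi_n,b_n,\delta_n,\ell_n)$ solve \eqref{forced}, where $\psi_n$ is even, $2\ell_n$-periodic, and nonincreasing on $[0,\ell_n]$. Assume that $\ell_n\to\infty$, $\psi_n(0)\to M$, and $\psi_n(\ell_n)\to m<M$. Then there is a barrier for $(m,M)$. If all $\delta_n$ vanish, there is one with $f(e_-)=f(e_+)$.
\end{lemma}

\begin{proof}
The zeroth and first Fourier coefficients of \eqref{forced} show that $b_n$ and $\delta_n$ are bounded. Hence all derivatives of $\psi_n$ are bounded uniformly in $n$. Along a subsequence, $b_n\to b$, $\delta_n\to\delta$, $\psi_n\to\phi_+$, and $\psi_n(\cdot+\ell_n)\to\phi_-$, locally uniformly with all derivatives. The limits are even, have the required monotonicity and values at $0$, and solve
$$
D^{\alpha}\phi_{\pm}+b\mp\delta=f(\phi_{\pm}).
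$$
Their backgrounds therefore satisfy $f(e_{\pm})=b\mp\delta$. Since $\psi_n(x)\ge\psi_n(\ell_n-x)$ for $0\le x\le\ell_n/2$, we also have $e_+\ge e_-$.

It remains to show that $f'(e_{\pm})\le0$. Since $\delta_n\ge0$, the function $w_n=-\psi_n'$ satisfies \eqref{w-eq} with ``$\ge$'' in place of equality, and so it is positive on $(0,\ell_n)$. Restrict the integral to $I=[R,2R]$, divide by $w_n(x)$, and integrate over $x\in I$. The symmetry of the kernel and the inequality $s+s^{-1}\ge2$ give
$$
R\ge\min_I q(\psi_n)\iint_{I\times I}k_{\ell_n}(x,x')\,dx\,dx'.
$$
Let $n\to\infty$ and then $R\to\infty$. Since $R^{-1}\iint_{I\times I}k_{\infty}\to1/\Lambda$, we obtain $q(e_+)\le\Lambda$, that is, $f'(e_+)\le0$. The argument for $e_-$ uses the interval $\ell_n-I$.
\end{proof}

\begin{remark}\label{rem-background}
The last step also works with $\ell_n=\infty$. Thus $f'(\phi(\infty))\le0$ whenever $\phi$ is a locally uniform limit of a bounded sequence of nonconstant even solutions that are nonincreasing on $[0,\infty)$. In particular, the condition $f'(e)\le0$ in Definition \ref{def-barrier} is a restriction only for constants.
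\end{remark}

\begin{proof}[Proof of Theorem \ref{main-1}]
In view of Lemma \ref{lem-monotone} and Corollary \ref{cor-unique}, we only have to show that (a) or (b) holds. Let $\mathcal{C}$ be the closed convex set of continuous, even, $2\pi$-periodic functions $v$ which are nonincreasing on $[0,\pi]$ and satisfy $v(0)=M$, $v(\pi)=m$. For $v\in\mathcal{C}$ and $\kappa>0$, set
$$
r:=f(v)+\Lambda v,\qquad T_{\kappa}v:=(\kappa D^{\alpha}+\Lambda)^{-1}r .
$$
The functions $r$, $e^{-sD^{\alpha}}r$, and $T_{\kappa}v$ are even and nonincreasing on $[0,\pi]$. Let $\omega(s)$ be the oscillation of $e^{-sD^{\alpha}}r$. It is continuous, nonincreasing, positive at $s=0$, and tends to $0$ as $s\to\infty$, uniformly in $v$. Hence
$$
H(\kappa,v):=T_{\kappa}v(0)-T_{\kappa}v(\pi)=\int_0^{\infty}e^{-\Lambda s}\omega(\kappa s)\,ds
$$
is jointly continuous, is strictly decreasing in $\kappa$, and tends to $0$ as $\kappa\to\infty$, uniformly in $v$.

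Fix $\kappa_0>0$. The functions
$$
\kappa(v):=\min\{\kappa\ge\kappa_0:\ H(\kappa,v)\le M-m\},\qquad
\rho(v):=\tfrac12\big(M-m-H(\kappa(v),v)\big)\ge0
$$
are continuous and bounded on $\mathcal{C}$, and $\rho(v)>0$ implies $\kappa(v)=\kappa_0$. Consider the map
$$
v\mapsto T_{\kappa(v)}v+\rho(v)\cos x+{\rm const},
$$
with the constant chosen so that the value at $0$ is $M$. It maps $\mathcal{C}$ continuously into an equicontinuous subset of $\mathcal{C}$. By Schauder's theorem it has a fixed point $v$.

Define $\ell$ by $\kappa(v)=(\pi/\ell)^{\alpha}$. Then $\psi(x):=v(\pi x/\ell)$ solves \eqref{forced} with $\delta=\rho(v)(\kappa(v)+\Lambda)$ and some $b$. If $\delta=0$ for some choice of $\kappa_0$, then (a) holds by Lemma \ref{lem-monotone}. Otherwise $\ell=\pi\kappa_0^{-1/\alpha}$ for every $\kappa_0$, and (b) follows from Lemma \ref{lem-limit} as $\kappa_0\to0$.
\end{proof}

For the continuation we need the infinitesimal version of uniqueness. The parameters $\varepsilon$ and $\beta$ below represent variations of the period and of $b$.

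\begin{lemma}\label{lem-linear}
Let $\psi$ be a periodic wave. Suppose that a smooth, even, $2\ell$-periodic function $h$ and numbers $\varepsilon,\beta$ satisfy
\begin{equation}\label{linear}
\mathcal{L}h+\varepsilon\alpha D^{\alpha}\psi+\beta=0,\qquad h(0)=h(\ell)=0 .
\end{equation}
Then $h=0$ and $\varepsilon=\beta=0$.
\end{lemma}

\begin{proof}
We may assume that $\varepsilon\ge0$. Let $V$ and $Z$ be the extensions of $\psi$ and $h$, and let $W:=-V_x$, which is positive for $0<x<\ell$, $y\ge0$. Set
$$
K^0:=Z+\varepsilon(xV_x+\alpha yV_y)-\beta y,\qquad K^1:=K^0+\varepsilon\ell W .
$$
These functions are harmonic, because \eqref{harmonic} is invariant under $(x,y)\mapsto(\lambda x,\lambda^{\alpha}y)$ and $yV_{yy}=-ya(y)V_{xx}\to0$ as $y\to0$. By \eqref{linear} and $\mathcal{L}\psi'=0$, each of $K^0$, $K^1$, $W$ satisfies $-K_y=f'(\psi)K$ at $y=0$. This gives (A1).

To prove (A2), suppose that $\Omega$ is a bounded nodal domain of $K\in\{K^0,K^1\}$ which misses the sides. Then $K$ vanishes somewhere on the horizontal segment joining a point of $\Omega$ to either side. Hence $|K|\le C\min(x,\ell-x)$ on $\Omega$. For $0<x<\ell$, the quotient $\xi:=K/W$ satisfies
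$$
(W^2\xi_y)_y+(aW^2\xi_x)_x=0,\qquad\xi_y(x,0)=0 .
$$
Let $\zeta\in C_c^{\infty}(0,\ell)$ equal $1$ on $[\delta,\ell-\delta]$, with $|\zeta'|\le2/\delta$. Testing with the compactly supported Lipschitz function $\zeta^2\xi\mathbf{1}_{\Omega}$ gives
$$
\iint_{\Omega}\zeta^2W^2(\xi_y^2+a\xi_x^2)\le4\iint_{\Omega}aK^2(\zeta')^2\le C\delta .
$$
Letting $\delta\to0$, we find $\xi_y=0$ in $\Omega$. This is impossible, since $\xi$ vanishes where an upward vertical line leaves $\Omega$.

We have $K^0\le K^1$ on $S$. The function $K^0$ is even about $0$, the function $K^1$ is even about $\ell$, and they vanish at the respective corners. Moreover,
$$
K^0_x(\ell,y)=\varepsilon\ell V_{xx}(\ell,y)\ge0,\qquad K^1_x(0,y)=-\varepsilon\ell V_{xx}(0,y)\ge0,\qquad\gamma_0=\gamma_1=-\beta .
$$
By Proposition \ref{prop-compare}, either $h+\varepsilon x\psi'$ or $h+\varepsilon(x-\ell)\psi'$ vanishes on $\R$. Periodicity forces $\varepsilon=0$ and $h=0$, and then $\beta=0$.
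\end{proof}

\begin{proof}[Proof of Theorem \ref{main-2}]
Write $\psi(x)=\varphi(kx)$ with $k=\pi/\ell$. For $s\ge3$, consider the map
$$
(\varphi,k,b)\mapsto\big(k^{\alpha}D^{\alpha}\varphi+c\varphi+b-N(\varphi),\ \varphi(0)-M,\ \varphi(\pi)-m\big)
$$
from $H^{s+\alpha}_{\rm per,even}\times\R_+\times\R$ to $H^s_{\rm per,even}\times\R^2$. It is smooth, also in $(c,m,M)$. Its derivative at a periodic wave is a Fredholm operator of index zero. An element of the kernel is smooth and solves \eqref{linear} with $\varepsilon=\dot k/k$ and $\beta=\dot b$, so the derivative is invertible. The implicit function theorem gives a smooth solution for all nearby $(c,m,M)$. This solution has a single-lobe profile by the strict inequalities in Lemma \ref{lem-monotone}, and it is the only periodic wave with these parameters by Theorem \ref{main-1}. This proves openness and smoothness.

We next show that the odd part of ${\rm Ker}(\mathcal{L})$ is spanned by $w=-\psi'$. An odd element $h$ of the kernel satisfies \eqref{w-eq} in place of $w$, so $|h|\le\int_0^{\ell}k_{\ell}\,q(\psi)|h|\,dx'$. Multiplying by $q(\psi)w$ and integrating over $(0,\ell)$ gives equality. Hence $h$ does not change sign on $(0,\ell)$. The same holds for $h-\lambda w$ with any $\lambda$, so $h$ is a multiple of $w$. The odd part of the kernel of $\mathcal{L}|_{\{1,\psi\}^{\perp}}$ is the same space.

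By the invertibility just proved, differentiation of the family identifies the vectors $(\dot c,\dot m,\dot M)\in\R^3$ with all solutions $(h,\varepsilon,\beta,\dot c)$ of
$$
\mathcal{L}h+\varepsilon\alpha D^{\alpha}\psi+\beta+\dot c\,\psi=0,\qquad h\ \text{even and }2\ell\text{-periodic}.
$$
Here $h(0)=\dot M$, $h(\ell)=\dot m$, $\varepsilon=-\dot\ell/\ell$, and $\beta=\dot b$. The even part of ${\rm Ker}(\mathcal{L})$ corresponds to $\dot c=\dot\ell=\dot b=0$. When $\dot\ell=0$, we have $\dot{\mathcal{M}}=\langle h,1\rangle$ and $\dot{\mathcal{F}}=\langle h,\psi\rangle$. Thus the even part of the kernel of $\mathcal{L}|_{\{1,\psi\}^{\perp}}$ corresponds to $\dot\ell=\dot{\mathcal{M}}=\dot{\mathcal{F}}=0$. Counting dimensions gives \eqref{kernels}.
\end{proof}

\section{Periodic waves of the fractional mKdV equation}

This section proves Theorem \ref{main-3} by finding all barriers for $N(u)=2u^3$ and $\alpha\in(\frac12,2)$. Since $f$ is odd, depression profiles are the negatives of elevation profiles. The equation has the scaling symmetry
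\begin{equation}\label{scaling}
\psi(x)\mapsto\lambda\psi(\lambda^{2/\alpha}x),\qquad
(c,b,m,M,\ell)\mapsto(\lambda^2c,\lambda^3b,\lambda m,\lambda M,\lambda^{-2/\alpha}\ell),\qquad\lambda>0 .
\end{equation}
The restriction $\alpha>\frac12$ enters through a special case of the known subcritical Liouville theorem. We include a short proof.

\begin{lemma}\label{lem-liouville}
If a bounded solution $v\ge0$ of $D^{\alpha}v=2v^3$ is even and nonincreasing on $[0,\infty)$, then $v\equiv0$.
\end{lemma}

\begin{proof}
Suppose $v\not\equiv0$. Let $\zeta\in C^{\infty}(\R)$ be positive on $(-1,1)$ and zero elsewhere. Since $D^{\alpha}\zeta$ is continuous and is negative for $|x|\ge1$, we have $D^{\alpha}\zeta\le C\zeta$. Testing the equation with $\zeta(x/R)$ gives $2v(R)^2\le CR^{-\alpha}$. Hence $v\in L^4(\R)$.

For $\lambda>1$, let $v_{\lambda}(x):=v(\lambda x)\le v(x)$. The quantity
$$
\langle v-e^{-sD^{\alpha}}v,D^{\alpha}v_{\lambda}\rangle=\int_0^s\langle e^{-\tau D^{\alpha}}D^{\alpha}v,D^{\alpha}v_{\lambda}\rangle\,d\tau
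$$
is symmetric in $v$ and $v_{\lambda}$. As $s\to\infty$, the semigroup tends to zero strongly in $L^4$, and we obtain $\lambda^{\alpha}\int vv_{\lambda}^3=\int v_{\lambda}v^3$. Therefore
$$
(\lambda^{\alpha}-1)\int v_{\lambda}^4\le\int vv_{\lambda}(v^2-v_{\lambda}^2)\le\frac12\int(v^4-v_{\lambda}^4)=\frac{\lambda-1}{2}\int v_{\lambda}^4 .
$$
Letting $\lambda\to1$ gives $\alpha\le\frac12$, a contradiction.
\end{proof}

If $c<0$, then $f'>0$ and there are no elevation profiles. If $c=0$, the only one is $\phi\equiv0$, by Lemma \ref{lem-liouville}. In both cases Theorem \ref{main-1} gives a periodic wave for all $m<M$.

For $c>0$ we use \eqref{scaling} to set $c=6$, so that $f(u)=2u^3-6u$. Backgrounds lie in $[-1,1]$, where $f$ is strictly decreasing. By Lemma \ref{lem-solitary}, an elevation profile is determined by $M=\phi(0)$. Let $J$ be the set of these values $M$. Let $E(M)$ be the corresponding background, and set $E:=-\infty$ outside $J$. Then $[-1,1]\subset J\subset[-1,\infty)$, and $E(M)=M$ on $[-1,1]$. The last inequality in \eqref{barrier} now follows from $e_-\le e_+$, so Theorem \ref{main-1} becomes
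\begin{equation}\label{criterion-6}
(6,m,M)\in\mathcal{O}\quad\Longleftrightarrow\quad E(M)+E(-m)<0\qquad(m<M).
\end{equation}
It remains to describe $J$ and $E$.

\begin{lemma}\label{lem-J}
The set $J$ is compact, $E$ is continuous on $J$, and $E=-1$ at every boundary point of $J$.
\end{lemma}

\begin{proof}
Let $\phi_n$ be elevation profiles with $M_n=\phi_n(0)>1$. If $M_n\to\infty$, a subsequence of $M_n^{-1}\phi_n(M_n^{-2/\alpha}x)$ converges to a function $v$ as in Lemma \ref{lem-liouville} with $v(0)=1$. Thus $J$ is bounded. If $M_n\to M$ and $E(M_n)\to e$, a subsequence of $\phi_n$ converges to a solution $\phi$ with $\phi(0)=M$ and $b=f(e)$. By Remark \ref{rem-background}, $\phi$ is an elevation profile. Its background is $e$, because $f$ is injective on $[-1,1]$. Hence $J$ is closed and $E$ is continuous on $J$.

Let $M>-1$ be a boundary point of $J$, and take $M_n\notin J$ with $M_n\to M$. By \eqref{criterion-6}, there are periodic waves with trough $-1$ and crest $M_n$, but none with trough $-1$ and crest $M$. The derivatives of these waves are uniformly bounded, so their half-periods $\ell_n$ are bounded away from zero. If $\ell_n$ had a bounded subsequence, a limit of the waves would be a periodic wave with crest $M$, by Lemma \ref{lem-monotone}. Thus $\ell_n\to\infty$. Lemma \ref{lem-limit} gives a barrier for $(-1,M)$ with $f(e_+)=f(e_-)$. Hence $E(M)=e_+=e_-=-E(1)=-1$.
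\end{proof}

The next lemma excludes gaps in $J$. Its proof compares a solitary wave with a periodic wave rescaled independently in amplitude and length. The infinitesimal form of this two-parameter rescaling is familiar from uniqueness proofs for local equations \cite{K}.

\begin{lemma}\label{lem-gap}
Let $M_1\in J$ satisfy $M_1>1$ and $e:=E(M_1)\le0$. Then $E(M_2)\ge e$ for every $M_2\in(e,M_1)$.
\end{lemma}

\begin{proof}
Suppose that $E(M_2)<e$. By \eqref{criterion-6}, there is a periodic wave $(\psi,b,\ell)$ with trough $e$ and crest $M_2$. Let $\phi$ be the elevation profile with $\phi(0)=M_1$, and put
$$
g(v):=f(e+v)-f(e)=2v^3-6|e|v^2-6(1-e^2)v,\qquad\beta:=b-f(e)=-D^{\alpha}\psi(\ell)>0 .
$$
Let $V_1>0$ be the extension of $\phi-e$. Let $V_2$ be the extension of $\psi-e$, minus $\beta y$. Both satisfy $-\partial_yV_j=g(V_j)$ at $y=0$.

By \eqref{harmonic}, $V_2(\ell,\cdot)$ is concave. It vanishes together with its derivative at $y=0$, so $V_2(\ell,y)\le0$. Set $\eta_j(y):=V_j(0,y)$. Then $\eta_1(0)>\eta_2(0)>0$ and $\eta_j'(0)=-g(\eta_j(0))$. The function $\eta_2=-\beta y+O(1)$ is convex, so $\eta_2'\le-\beta$. In particular $g(\eta_2(0))>0$, and $\eta_2$ has a unique zero $T$.

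\emph{Step 1: choice of the rescaling.} For $\mu\ge1$, let
$$
\Delta_{\mu}(s):=\frac{\eta_1(s/\mu)}{\eta_2(s)},\qquad0\le s<T .
$$
Let $\Sigma$ be the set of $\mu\ge1$ for which some $s\in[0,T)$ satisfies
\begin{equation}\label{witness}
\Delta_{\mu}'(s)\le0,\qquad\Delta_{\mu}(s)\le\sqrt{\mu}.
\end{equation}
The set $\Sigma$ is closed, since $\Delta_{\mu}(s)\to\infty$ as $s\to T$, uniformly in $\mu$. It is bounded, since $\Delta_{\mu}'/\Delta_{\mu}\ge\beta/\eta_2(0)-C/\mu$. Because $g(v)/v^3$ is strictly increasing for $v>0$,
$$
\mu_0:=\frac{g(\eta_1(0))/\eta_1(0)}{g(\eta_2(0))/\eta_2(0)}>\frac{\eta_1(0)^2}{\eta_2(0)^2}>1 .
$$
Since $\Delta_{\mu_0}'(0)=0$, this shows that $\mu_0\in\Sigma$.

Fix $\mu:=\max\Sigma>1$ and a point $s_*$ satisfying \eqref{witness}, and set $A:=\Delta_{\mu}(s_*)\le\sqrt{\mu}$. Passing to the limit from larger values of $\mu$ shows that
$$
\Delta_{\mu}'\ge0\quad\text{wherever}\quad\Delta_{\mu}<\sqrt{\mu}.
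$$
This has three consequences. First, $\Delta_{\mu}'(s_*)=0$. Second, $\{\Delta_{\mu}<A\}$ is an interval $[0,s_0)$, possibly empty, with $s_0\le s_*$. Third, if $A<\sqrt{\mu}$, then $\Delta_{\mu}\le A$ on $[0,s_*]$.

On the half-strip $S$ of width $\mu^{-1/\alpha}\ell$, consider the even harmonic function
$$
Y:=V_1-\widetilde V,\qquad\widetilde V(x,y):=AV_2(\mu^{1/\alpha}x,\mu y).
$$
It is positive on the right side and for $y\ge T/\mu$. It vanishes together with its gradient at $p:=(0,y_*)$, where $y_*:=s_*/\mu$. It is nonnegative on the left side above $p$. If $A<\sqrt{\mu}$, it is nonpositive on the left side below $p$.

The boundary nonlinearity of $\widetilde V$ is $\tilde g(v)=A\mu g(v/A)$, and
$$
\frac{g(v)-\tilde g(v)}{v^3}=-2\Big(\frac{\mu}{A^2}-1\Big)+\frac{6|e|}{v}\Big(\frac{\mu}{A}-1\Big)+\frac{6(1-e^2)(\mu-1)}{v^2}.
$$
Since $A\le\sqrt{\mu}<\mu$, the right-hand side decreases strictly from $+\infty$ as $v$ increases from $0$. Thus there is $v_*\in(0,\infty]$ such that $g>\tilde g$ on $(0,v_*)$ and $g<\tilde g$ on $(v_*,\infty)$. It is finite only if $A<\sqrt{\mu}$. By Lemma \ref{lem-slide}, a bounded nodal domain of $Y$ which misses both sides contains a bottom point at which
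\begin{equation}\label{levels}
V_1<v_*\ \text{ if the domain is positive},\qquad V_1>v_*\ \text{ if the domain is negative}.
\end{equation}
Note that every negative nodal domain of $Y$ is bounded and misses the right side.

\emph{Step 2: the case $y_*=0$.} Here $Y(0,0)=Y_y(0,0)=0$ gives $v_*=V_1(0,0)=\max V_1$. Also $Y\ge0$ on the left side. By \eqref{levels}, $Y$ has no negative nodal domain. Lemma \ref{lem-max}(a) gives $Y\equiv0$, a contradiction.

\emph{Step 3: the case $y_*>0$.} After a stretching of $x$, the leading Taylor polynomial of $Y$ at $p$ solves Laplace's equation. It is even in $x$ and has degree $n\ge2$. It is therefore a nonzero multiple of $r^n\cos n\theta$, where $\theta\in[0,\pi]$ is measured from the downward direction. Near $p$, the signs of $Y$ alternate along the rays $\theta=j\pi/n$, $0\le j\le n$. The sign on the upward ray $j=n$ is positive. Let $\Omega_-$ be the negative nodal domain containing an initial piece of the ray $j=n-1$. Let $\Omega_+$ be the positive nodal domain containing an initial piece of the ray $j=n-2$.

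Suppose that $\Omega_-$ meets the left side. Then it contains a point $(0,y')$ with $0<y'<y_*$. Join $p$ to this point by an arc in $\Omega_-\cup\{p\}$ which starts along the ray $j=n-1$. The arc cuts off a bounded part of $S$ which contains $\Omega_+$ and misses the bottom and the right side. This contradicts Lemma \ref{lem-max}(b).

Hence $\Omega_-$ misses both sides. By \eqref{levels}, it contains a point $(x',0)$ with $V_1(x',0)>v_*$. In particular $A<\sqrt{\mu}$, so $Y\le0$ on the left side below $p$. Join $p$ to $(x',0)$ by an arc of the same kind. It cuts off a bounded part of $S$ which contains $\Omega_+$. Thus $\Omega_+$ misses both sides, and its bottom points have $x<x'$. At these points $V_1>v_*$, which contradicts \eqref{levels}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-3}]
Let $M_*:=\max J$. By Lemma \ref{lem-J}, $E(M_*)=-1$, so $M_*>1$. Lemma \ref{lem-gap} with $M_1=M_*$ gives $J=[-1,M_*]$. Let $M_0\in(1,M_*)$ be the largest zero of $E$. Then $E<0$ on $(M_0,M_*]$. By Lemma \ref{lem-gap}, $E$ is nonincreasing there and nonnegative on $[0,M_0]$. This proves (i). Part (ii) follows from \eqref{criterion-6}, \eqref{scaling}, and the discussion of $c\le0$.

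By Theorem \ref{main-2}, $\ell$ is smooth on $\mathcal{O}$. Each orbit of \eqref{scaling} in $\mathcal{O}$ crosses each of the sets $\{\ell=\pi\}$ and $\{M-m=2\}$ exactly once, and transversally. Hence $\{\ell=\pi\}$ is a smooth surface diffeomorphic to the open set
$$
\mathcal{P}:=\{(c,s)\in\R^2:\ (c,s-1,s+1)\in\mathcal{O}\}.
$$
The map $(c,m,M)\mapsto(\psi,c,b)$ embeds this surface in $H^{\alpha}_{\rm per}\times\R^2$, because $c$, $\psi(\pi)$, and $\psi(0)$ are bounded linear functionals. It remains to show that $\mathcal{P}$ is connected and simply connected.

The set $\mathcal{P}$ contains $\{c\le0\}$. The map $(c,s)\mapsto(u,v):=\sqrt{6/c}\,(1+s,1-s)$ is a homeomorphism of $\{c>0\}$ onto $\Pi:=\{u+v>0\}$. It takes $\R^2\setminus\mathcal{P}$ onto the bounded set
$$
\mathcal{K}:=\{(u,v)\in\Pi:\ E(u)+E(v)\ge0\}.
$$

Let $(u,v)\in\Pi\setminus\mathcal{K}$. By symmetry we may assume that $E(u)<0$, so that $u>M_0$ or $u<0$. If $u>M_0$, we increase $u$ to infinity. If $u<0$, then $v>1$, since otherwise $E(u)+E(v)=u+v>0$. In this case we decrease $u$, if necessary, into $(-v,-1)$, and then increase $v$ to infinity. By (i), these paths stay in $\Pi\setminus\mathcal{K}$. Since $\mathcal{K}$ is bounded, $\Pi\setminus\mathcal{K}$ is connected, and so is $\mathcal{P}$.

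Let $(u,v)\in\mathcal{K}$, and assume by symmetry that $E(u)\ge0$. By (i), we can move $v$ monotonically to $1$, and then $u$ to $1$, within $\mathcal{K}$. Thus $\mathcal{K}$ is connected. It contains the points $(u,1)$ with $-1<u\le1$, for which $c\to\infty$ as $u\to-1$. Hence $\R^2\setminus\mathcal{P}$ is connected and unbounded. Therefore $\mathcal{P}$ is a simply connected planar domain, and it is diffeomorphic to $\R^2$.
\end{proof}

\section{Examples of periodic waves}

We compare the results with two cases in which the waves are explicit.

\subsection{Benjamin--Ono equation}

Let $\alpha=1$ and $N(u)=u^2$. After adding a constant to $\psi$, we may take $c=0$. The classical periodic waves are
$$
\psi(x)=\frac{k\sinh\gamma}{\cosh\gamma-\cos kx}-\frac k2\coth\gamma,\qquad k,\gamma>0 .
$$
They have $M+m=k\coth\gamma$ and $M-m=2k/\sinh\gamma$. Each pair $m<M$ with $M+3m>0$ therefore occurs exactly once, with
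$$
b=\frac{(M+m)^2}{4},\qquad\ell=\frac{2\pi}{\sqrt{(M+3m)(3M+m)}}.
$$
If $M+3m\le0$, a barrier is formed by $\phi_-\equiv m$ together with $\phi_+\equiv M$ when $M\le0$, and together with the soliton
$$
\phi_+(x)=-\frac M3+\frac{12M}{9+4M^2x^2}
$$
when $M>0$. By Theorem \ref{main-1} there are no other single-lobe waves, in agreement with \cite{AT}.

\subsection{Local case $\alpha=2$}

For the mKdV equation, a wave with trough $m$ and crest $M$ satisfies
\begin{equation}\label{quadrature}
(\psi')^2=(M-\psi)(\psi-m)\big[\psi^2+(M+m)\psi+M^2+Mm+m^2-c\big],
\end{equation}
and it exists exactly when the last factor is positive on $[m,M]$. A zero of this factor at $\psi=m$ corresponds to a solitary wave on the background $m$. For $c=6$, the counterpart of the function $E$ in Theorem \ref{main-3} is
$$
E(M)=\frac{\sqrt{18-2M^2}-M}{3},\qquad1\le M\le3,
$$
so that $M_0=\sqrt6$ and $M_*=3$. The value $M_0$ gives the soliton on the zero background, and $M_*$ gives the algebraic soliton. For $M>1$ and $m<-1$, the equality $E(M)+E(-m)=0$ means that the last factor in \eqref{quadrature} has a double zero in $(m,M)$. As this curve is approached, the periodic wave splits into two solitary waves of opposite polarity.

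\section{Discussion}

The speed, the trough, and the crest are global coordinates on the set of single-lobe periodic waves of \eqref{fkdv}, for every smooth nonlinearity. For the fractional mKdV equation, the range of these coordinates is described by the single function $E$.

Several questions about this equation are not answered here. For $\alpha=2$, formula \eqref{quadrature} shows that $\ell$ increases with $c$ at fixed $(m,M)$, so that $(m,M)$ alone are coordinates on the surface of $2\pi$-periodic waves. We have not proved this for $\alpha<2$, nor that $E$ is monotone on $[1,M_0]$. We also have not determined which part of the surface consists of minimizers of the variational problem in \cite{NLP}, or which part is stable. By Theorem \ref{main-2}, a first step is to locate the zeros of $\det\partial(\ell,\mathcal{M},\mathcal{F})/\partial(c,m,M)$, which is a smooth function on the entire family.

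\appendix

\section{Symmetry of single-lobe profiles}

We prove the first statement of Lemma \ref{lem-monotone}. The argument is an infinitesimal form of continuous Steiner symmetrization \cite{Brock}. Symmetry was obtained for constrained minimizers in \cite{CCM}, and for related equations under a reflection criterion in \cite{BP}.

Translate the wave so that it has minima at $0$ and $2\ell$. For $u\in(m,M)$, the set $\{\psi>u\}\cap(0,2\ell)$ is an interval with midpoint $\nu(u)$ and radius $r(u)\in(0,\ell)$. These intervals are nested, so
\begin{equation}\label{midpoints}
|\nu(u)-\nu(v)|\le|r(u)-r(v)|<\ell .
\end{equation}
Let $\Phi_v:=G*\mathbf{1}_{\{\psi>v\}}$, and set
$$
B(u,v):=\Phi_v\big(\nu(u)-r(u)\big)-\Phi_v\big(\nu(u)+r(u)\big).
$$
By \eqref{integral}, $\psi={\rm const}+\int_m^Mq(v)\Phi_v\,dv$. Since $\psi$ takes the value $u$ at both points $\nu(u)\pm r(u)$,
\begin{equation}\label{balance}
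\int_m^Mq(v)B(u,v)\,dv=0\qquad\text{for all }u\in(m,M).
\end{equation}

For $0<x<\ell$ we have $\Phi_v'(\nu(v)+x)=-k_{\ell}(x,r(v))<0$. Thus $\Phi_v$ is a strictly decreasing function of the distance to $\nu(v)+2\ell\mathbb{Z}$. Together with \eqref{midpoints}, this shows that $B(u,v)$ has the strict sign of $s:=\nu(u)-\nu(v)$. If $\Gamma$ is the odd primitive of $G_{\ell}$, then
$$
B(u,v)=-\sum_{\sigma,\tau\in\{1,-1\}}\sigma\tau\,\Gamma\big(s+\sigma r(u)+\tau r(v)\big),
$$
so $B(v,u)=-B(u,v)$. Multiplying \eqref{balance} by $q(u)\nu(u)$, integrating, and symmetrizing gives
$$
\int_m^M\!\!\int_m^Mq(u)q(v)\big(\nu(u)-\nu(v)\big)B(u,v)\,du\,dv=0 .
$$
The integrand is positive wherever $\nu(u)\ne\nu(v)$. Hence the continuous function $\nu$ is constant, and $\psi$ is even about its crest.

\begin{thebibliography}{99}

\bibitem{AT} C.J. Amick and J.F. Toland, Uniqueness and related analytic properties for the Benjamin--Ono equation---a nonlinear Neumann problem in the plane, Acta Math. 167 (1991), 107--126.

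\bibitem{BK} R. Ba\~nuelos and T. Kulczycki, The Cauchy process and the Steklov problem, J. Funct. Anal. 211 (2004), 355--423.

\bibitem{BN} H. Berestycki and L. Nirenberg, On the method of moving planes and the sliding method, Bol. Soc. Brasil. Mat. 22 (1991), 1--37.

\bibitem{Brock} F. Brock, Continuous Steiner-symmetrization, Math. Nachr. 172 (1995), 25--48.

\bibitem{BP} G. Bruell and L. Pei, Symmetry of periodic traveling waves for nonlocal dispersive equations, arXiv:2101.05739.

\bibitem{CCM} X. Cabr\'e, G. Csat\'o, and A. Mas, Periodic solutions to integro-differential equations: variational formulation, symmetry, and regularity, arXiv:2404.06462.

\bibitem{CS} L. Caffarelli and L. Silvestre, An extension problem related to the fractional Laplacian, Comm. Partial Differential Equations 32 (2007), 1245--1260.

\bibitem{Stokes} Convexity of extreme Stokes waves in finite depth, preprint, arXiv:2612.34581.

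\bibitem{FW} M.M. Fall and T. Weth, Nondegeneracy properties and uniqueness of positive solutions to a class of fractional semilinear equations, arXiv:2310.10577.

\bibitem{FL} R.L. Frank and E. Lenzmann, Uniqueness of non-linear ground states for fractional Laplacians in $\R$, Acta Math. 210 (2013), 261--318.

\bibitem{FLS} R.L. Frank, E. Lenzmann, and L. Silvestre, Uniqueness of radial solutions for the fractional Laplacian, Comm. Pure Appl. Math. 69 (2016), 1671--1726.

\bibitem{HS} S. Hakkaev and A.G. Stefanov, Stability of periodic waves for the fractional KdV and NLS equations, arXiv:1907.05149.

\bibitem{HJ} V.M. Hur and M.A. Johnson, Stability of periodic traveling waves for nonlinear dispersive equations, SIAM J. Math. Anal. 47 (2015), 3528--3554.

\bibitem{JZZ} Y. Jiang, X. Zeng, and H.S. Zhou, Uniqueness and nondegeneracy of positive solutions for a class of fractional Schr\"odinger equations in $\R$, arXiv:2611.20376.

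\bibitem{J} M.A. Johnson, Stability of small periodic waves in fractional KdV-type equations, SIAM J. Math. Anal. 45 (2013), 3168--3193.

\bibitem{K} M.K. Kwong, Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$, Arch. Rational Mech. Anal. 105 (1989), 243--266.

\bibitem{LP} U. Le and D.E. Pelinovsky, Periodic waves of the modified KdV equation as minimizers of a new variational problem, arXiv:2112.05231.

\bibitem{NLP1} F. Natali, U. Le, and D.E. Pelinovsky, New variational characterization of periodic waves in the fractional Korteweg--de Vries equation, Nonlinearity 33 (2020), 1956--1986.

\bibitem{NLP} F. Natali, U. Le, and D.E. Pelinovsky, Periodic waves in the fractional modified Korteweg--de Vries equation, arXiv:2006.14398.

\bibitem{T} J.F. Toland, The Peierls--Nabarro and Benjamin--Ono equations, J. Funct. Anal. 145 (1997), 136--150.

\end{thebibliography}

\end{document}
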